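\documentclass[leqno,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{\it Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\V}{{\rm V}}
\newcommand{\vol}{{\rm vol}}
\begin{document}
\title{Maximal number of zeros and mixed symplectic volume of Finsler sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a closed $n$-dimensional manifold and $\E_1,\ldots,\E_n$ fields of centrally symmetric convex bodies in $T^*X$. We prove a Bernstein-Kouchnirenko theorem for real functions on $X$ with semiclassical wave front sets in $\E_j$. The maximal number of their quantitatively nondegenerate common zeros is asymptotic to the mixed symplectic volume of $\E_1,\ldots,\E_n$ multiplied by $n!\,(2\pi h)^{-n}$. For linear combinations of the first $k_1,\ldots,k_n$ Laplace eigenfunctions of any Riemannian metric, this maximum is asymptotic to $n!\,(k_1\cdots k_n)^{1/n}$. We also find the sharp bounds for Betti numbers and volumes of common level sets of $m\le n$ such functions. This gives an asymptotically exact answer to Arnold's problem on Courant's theorem for systems of equations, valid outside a superpolynomially small set of levels.
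\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $X$ be a closed connected manifold of dimension $n$. Following D.Akhiezer and B.Kazarnovskii \cite{AK}, we use the name Finsler set, or $F$-set, for a field of compact convex sets $\E(x)\subset T_x^*X$ that varies continuously with $x$. In \cite{AK} an $F$-ellipsoid $\E_j$ is attached to each of $n$ Euclidean spaces of functions on $X$. The average number of common zeros of functions from these spaces is shown to be
\begin{equation}\label{AK}
{n!\over(2\pi)^n}\,\V^F_n(\E_1,\ldots,\E_n),
\end{equation}
where $\V_n^F$ is the mixed symplectic volume. The model for this result is the Bernstein-Kouchnirenko theorem \cite{Be}, which says more: it gives a bound that holds for every system and is attained. We prove a theorem of this stronger kind on an arbitrary $X$, with the same expression (\ref{AK}).

The statement is suggested by the torus $\R^n/2\pi\Z^n$. Trigonometric polynomials with frequencies in convex bodies $h^{-1}K_1,\ldots,h^{-1}K_n$ have at most $n!\,h^{-n}\V(K_1,\ldots,K_n)$ nondegenerate common zeros. This is (\ref{AK}) for the constant $F$-sets $h^{-1}K_j$. On a manifold, the frequencies of a function at a point $x$ are described by its semiclassical wave front set. Theorem \ref{first} says that if the wave front sets lie in $\E_1,\ldots,\E_n$, then the number of common zeros with Jacobian at least $h^N$ does not exceed (\ref{AK}) times $h^{-n}$, up to lower order terms. Here $N$ is arbitrary. Although we count only real zeros, the bound is attained for all centrally symmetric $F$-sets with nonempty interior. Theorem \ref{second} gives the corresponding bound for Betti numbers when there are $m\le n$ equations.

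The main application is to a problem of V.I.Arnold \cite[Problem 2003--10]{Ar}. He asked for an extension of Courant's theorem to systems of equations, that is, for estimates of topological invariants of the common zero set of several eigenfunctions in terms of the numbers of their eigenvalues. Let $f_j$ be a normalized linear combination of the first $k_j$ Laplace eigenfunctions of any metric on $X$, the numbers $k_j$ being large and comparable. We show that the system $f_1=c_1,\ldots,f_n=c_n$ has at most
$$(1+o(1))\ n!\,(k_1\cdots k_n)^{1/n}$$
solutions, unless $c$ belongs to a set of measure $O(k_1^{-\infty})$. For $m\le n$ equations, the sum of Betti numbers of the solution set is at most
$$(1+o(1))\ n!\sum_{a_1+\ldots+a_m=n,\ a_j\ge1}k_1^{a_1/n}\cdots k_m^{a_m/n}.$$
As in Courant's theorem, the main terms depend neither on the metric nor on the manifold. They are attained on every $X$ and for every metric, see Theorem \ref{third}. The exceptional set cannot be dispensed with, since a level set of an eigenfunction may have infinitely many components \cite{BLS}.

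Earlier results are of two kinds. For random functions, the average number of common zeros on homogeneous spaces is studied in \cite{Gi}, \cite{AK}, and average Betti numbers are estimated in \cite{GW}; see also the survey \cite{Ka}. For individual functions, the closest work is the coarse B\'ezout theorem of L.Buhovsky, J.Payette, I.Polterovich, L.Polterovich, E.Shelukhin and V.Stojisavljevi\'c \cite{BP}. It bounds the number of zeros visible at resolution $\delta$ by $C\delta^{-\varepsilon}\lambda^{n/2}$, where $\lambda$ is the largest eigenvalue involved and $C$ depends on $\varepsilon$ and on the metric. For the zeros counted in Theorem \ref{third} this gives $O(k^{1+\varepsilon})$. It is conjectured in \cite[\S1.3]{BP} that $\lambda^{n/2}$ can be replaced by $\sqrt{\lambda_1\cdots\lambda_n}$. We prove this product bound, with the exact constant and without restrictions on the ratios of eigenvalues, for the mean number of solutions over a polynomially small box of right-hand sides (Theorem \ref{fourth}). In its literal form the conjecture turns out to imply Yau's upper bound for nodal volume, which was recently disproved for smooth metrics \cite{OA}.

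The upper bounds follow Y.Yomdin's scheme of local approximation by algebraic objects \cite{YC}, also used in \cite{BP}. The difference is that we use trigonometric polynomials of growing degree on cubes of fixed size. Then nothing is lost in the main term, and Bernstein's theorem applies. The lower bounds rest on Proposition \ref{real}, which produces trigonometric systems with almost all roots real. The extremal functions are linear combinations of eigenfunctions. We do not know the best constants for single eigenfunctions.

The results are stated in Section \ref{main}. Section \ref{trig} deals with trigonometric polynomials. The passage to manifolds and the proofs of the theorems are in Section \ref{proofs}.

\section{Main results}\label{main}

\subsection{Maximal number of zeros}\label{max}
Fix a Riemannian metric $g$ on $X$. All functions are real and smooth, and $\Vert f\Vert$ is the $L^2$ norm. All convex sets, including the fibers of $F$-sets, are compact and symmetric with respect to $0$. The mixed volume in $\R^n$ is normalized by $\V(K,\ldots,K)=\vol(K)$, and $K[a]$ means that $K$ is repeated $a$ times. The mixed symplectic volume is
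$$\V_n^F(\E_1,\ldots,\E_n)=\int_X\V(\E_1(x),\ldots,\E_n(x))\,dx.$$
The integrand is computed in local coordinates and is a density on $X$.

\begin{definition}\label{localized}
For $0<h\le1$ let $\F(h)$ be a set of functions on $X$ of norm at most $1$. The family $\F$ is localized in an $F$-set $\E$ if the following holds. Take any function $\chi$ with compact support in a chart and any open set $W\subset\R^n$ containing $\E(x)$ for all $x\in{\rm supp}\,\chi$. Then for every $M$ there is a constant $C$ such that
\begin{equation}\label{decay}
\vert\widehat{\chi f}(\eta/h)\vert\le C\,h^M(1+\vert\eta\vert)^{-M}\qquad\hbox{for all }\eta\notin W,\ f\in\F(h).
\end{equation}
\end{definition}
\noindent
In the usual language \cite[\S8.4]{Zw}, the semiclassical wave front set is contained in $\E$, uniformly over the family. All our estimates are uniform in $f\in\F(h)$.

For $f=(f_1,\ldots,f_m)$ and $c\in\R^m$ put
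$$J_f=\vert df_1\wedge\ldots\wedge df_m\vert,\qquad Z(f,c)=f^{-1}(c).$$
We call a point $x$ {\it $\delta$-regular} if $J_f(x)\ge\delta$. For $m=n$ let $N_\delta(f)$ be the number of $\delta$-regular points in $Z(f,0)$.

\begin{theorem}\label{first}
{\rm (a)} Let $\F_j$ be localized in $\E_j$, $j=1,\ldots,n$, and let $N>0$. Then for all $f_j\in\F_j(h)$ one has
$$N_{h^N}(f)\le{n!\over(2\pi h)^n}\bigl(\V_n^F(\E_1,\ldots,\E_n)+o(1)\bigr),\qquad h\to0.$$
{\rm (b)} Assume that all sets $\E_j(x)$ have interior points. Then for every $\varepsilon>0$ there are families of functions $f_j=f_{j,h}$, localized in $\E_j$, such that for all small $h$
$$N_1(f)\ge{n!\over(2\pi h)^n}\bigl(\V_n^F(\E_1,\ldots,\E_n)-\varepsilon\bigr).$$
\end{theorem}
\noindent
The proof will be given in \ref{proof1}.

\subsection{Betti numbers}\label{Betti}
Let $1\le m\le n$. For convex sets and for $F$-sets put
\begin{gather*}
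\beta(K_1,\ldots,K_m)=n!\sum_{a_1+\ldots+a_m=n,\ a_j\ge1}\V(K_1[a_1],\ldots,K_m[a_m]),\\
{\mathfrak B}(\E_1,\ldots,\E_m)={1\over(2\pi)^n}\int_X\beta(\E_1(x),\ldots,\E_m(x))\,dx.
\end{gather*}
For $m=n$ the latter number is (\ref{AK}). For lattice polytopes, $\beta$ is, up to sign, the Euler characteristic of a generic complete intersection in $({\mathbb C}^*)^n$, by a theorem of A.Khovanskii \cite{Kh}. We write $b(Z)$ for the sum of the $\Z_2$-Betti numbers of $Z$. If $Z$ is finite, this is its cardinality.

\begin{theorem}\label{second}
Let $\F_j$ be localized in $\E_j$, $j=1,\ldots,m$, and let $\varepsilon,M>0$. Then for all small $h$ and all $f_j\in\F_j(h)$ there is a set $\Sigma\subset\R^m$ of measure at most $h^M$, such that every $c\notin\Sigma$ is a regular value of $f$ and
\begin{equation}\label{bound2}
b(Z(f,c))\le\bigl({\mathfrak B}(\E_1,\ldots,\E_m)+\varepsilon\bigr)h^{-n}.
\end{equation}
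\end{theorem}
\noindent
The proof will be given in \ref{proof2}. It shows that, for any fixed $N$ and small $h$, inequality (\ref{bound2}) holds whenever all points of $Z(f,c)$ are $h^N$-regular.

\subsection{Zeros of Laplacian eigenfunctions}\label{Laplace}
Choose an orthonormal basis of eigenfunctions of the Laplace operator $\Delta$ of $g$, ordered by increasing eigenvalue. Let $V(k)$ be the span of its first $k$ elements. Put
$${\mathfrak B}(k_1,\ldots,k_m)=n!\sum_{a_1+\ldots+a_m=n,\ a_j\ge1}k_1^{a_1/n}\cdots k_m^{a_m/n}.$$
Thus ${\mathfrak B}(k_1,\ldots,k_n)=n!\,(k_1\cdots k_n)^{1/n}$. For $m$ equal arguments the value is $n!\binom{n-1}{m-1}k$.

\begin{theorem}\label{third}
Let $1\le m\le n$ and $\varepsilon,M,R>0$. Assume that $k_i\le Rk_j$ for all $i,j$ and that $k=k_1$ is sufficiently large. Write ${\mathfrak B}={\mathfrak B}(k_1,\ldots,k_m)$.

{\rm (a)} Let $f_j\in V(k_j)$, $\Vert f_j\Vert\le1$. Then for all $c$ outside a set of measure at most $k^{-M}$, the set $Z(f,c)$ is a smooth manifold and
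$$b(Z(f,c))\le(1+\varepsilon){\mathfrak B}.$$
If $m=n$ then also $N_{k^{-M}}(f)\le(1+\varepsilon){\mathfrak B}$.

{\rm (b)} There exist $f_j\in V(k_j)$, $\Vert f_j\Vert\le1$, such that
$$b(Z(f,c))\ge(1-\varepsilon){\mathfrak B}$$
for almost all $c$ in a ball around $0$ whose radius does not depend on $k_1,\ldots,k_m$. If $m=n$ then also $N_1(f)\ge(1-\varepsilon){\mathfrak B}$.
\end{theorem}
\noindent
The proof will be given in \ref{proof3}. For $m<n$, part (b) uses the existence of asymptotically maximal real complete intersections in projective space \cite{IV}, \cite{Ber}. This result is not needed elsewhere in the paper.

\subsection{Eigenvalues of different orders}\label{different}
We now drop the assumption that the eigenvalues are comparable. Let $H(\lambda)$ be the span of all eigenfunctions with eigenvalues at most $\lambda$. We denote by $\sigma_p$ the volume of the unit $p$-sphere, so that $\sigma_0=2$, and by $\kappa_p$ the volume of the unit $p$-ball. They satisfy $p!\,\kappa_p\sigma_p=2(2\pi)^p$.

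Fix $N>0$. For $f_j\in H(\lambda_j)$, $j=1,\ldots,m$, let ${\mathfrak A}(f)$ be the mean value of $\vol_{n-m}Z(f,c)$ over the box $\vert c_j\vert\le\lambda_j^{-N}$. For $m=n$ this is the mean number of solutions.

\begin{theorem}\label{fourth}
As $\min\lambda_j\to\infty$,
$$\sup_{f_j\in H(\lambda_j),\ \Vert f_j\Vert\le1}{\mathfrak A}(f)=\Bigl({\sigma_{n-m}\over\sigma_n}+o(1)\Bigr)\sqrt{\lambda_1\cdots\lambda_m}\ \vol(X).$$
\end{theorem}
\noindent
The proof will be given in \ref{proof4}. For $m=n$, Weyl's law turns the right hand side into $(1+o(1))\,n!\,(k_1\cdots k_n)^{1/n}$, where $k_j=\dim H(\lambda_j)$. On an isotropy irreducible homogeneous space, the average number of common zeros of eigenfunctions found in \cite{Gi} and \cite[Theorem 5]{AK} is $n^{-n/2}$ times this main term. For $m=1$ the theorem says that Yau's upper bound, known for analytic metrics \cite{DF}, holds for every smooth metric in the mean over the levels $\vert c\vert\le\lambda^{-N}$.

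The conjecture in \cite{BP} concerns a different count. For $m=n$ let $z_0(f,\delta)$ be the number of components of the set $\{\vert f\vert<\delta\}$ that contain a zero of $f$.

\begin{proposition}\label{conj}
Let $n\ge2$. Suppose that for every $\delta>0$ there is a constant $C(\delta)$ such that
\begin{equation}\label{conjectured}
z_0(f,\delta)\le C(\delta)\sqrt{(1+\lambda_1)\cdots(1+\lambda_n)}
\end{equation}
for all $f_j\in H(\lambda_j)$ of norm $1$. Then the nodal volume of every eigenfunction on $X$ with eigenvalue $\lambda$ is at most $C\sqrt\lambda$.
\end{proposition}
\noindent
The proof will be given in \ref{proof5}. By the preprint \cite{OA}, the conclusion fails for a smooth metric on $S^3$, and hence so does (\ref{conjectured}).

\section{Trigonometric polynomials}\label{trig}

\subsection{Upper bounds}
Let $T=\R^n/\Gamma$ be a flat torus. A trigonometric polynomial is a real function on $T$ that is a finite linear combination of exponentials $e^{i\langle\omega,x\rangle}$. The covectors $\omega$ are its frequencies. A solution of a square system is nondegenerate if the Jacobian does not vanish there.

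Bernstein's theorem \cite{Be} states that $d$ Laurent polynomials with Newton polytopes $P_1,\ldots,P_d$ have at most $d!\,\V(P_1,\ldots,P_d)$ isolated common zeros in $({\mathbb C}^*)^d$. For generic coefficients there are exactly that many, all nondegenerate. Since mixed volume is monotone, we obtain the following lemma.

\begin{lemma}\label{BKK}
Trigonometric polynomials with frequencies in $K_1,\ldots,K_n$ have at most $(2\pi)^{-n}\vol(T)\,n!\,\V(K_1,\ldots,K_n)$ nondegenerate common zeros in $T$.
\end{lemma}

The next lemma is an application of the Cayley trick.

\begin{lemma}\label{Lagrange}
Let $p_0,\ldots,p_m$ have frequencies in $K_0,\ldots,K_m$. The number of nondegenerate solutions $(x,\mu)\in T\times\R^m$ of the system
\begin{equation}\label{Lsystem}
p_1=\ldots=p_m=0,\qquad dp_0=\mu_1dp_1+\ldots+\mu_mdp_m
\end{equation}
does not exceed $(2\pi)^{-n}\vol(T)$ times
\begin{equation}\label{Lbound}
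n!\sum_{b_0+\ldots+b_m=n-m,\ b_j\ge0}\V(K_1,\ldots,K_m,K_0[b_0],\ldots,K_m[b_m]).
\end{equation}
As $K_0$ shrinks to $\{0\}$, the number {\rm(\ref{Lbound})} tends to $\beta(K_1,\ldots,K_m)$.
\end{lemma}
\begin{proof}
We may assume that $\Gamma=2\pi\Z^n$. Take any finite set of nondegenerate solutions and add small generic constants to the $n+m$ equations. The solutions persist, and all their coordinates $\mu_j$ become nonzero. The Newton polytopes of the first $m$ equations lie in $K_j\times\{0\}$. Those of the other $n$ equations lie in
$$C={\rm conv}\bigl(K_0\times\{0\},\,K_1\times\{e_1\},\ldots,K_m\times\{e_m\}\bigr)\subset\R^{n+m}.$$
So there are at most $(n+m)!\,\V(K_1,\ldots,K_m,C[n])$ solutions. This number is $n!$ times the coefficient of $t_1\cdots t_m$ in
$$\vol_{n+m}\Bigl(C+\sum_{j\ge1}t_jK_j\Bigr)=\int\vol_n\Bigl(\sum_{j\ge0}s_jK_j+\sum_{j\ge1}t_jK_j\Bigr)ds_1\ldots ds_m,$$
where the integral is over the simplex $s_j\ge0$, $s_0+\ldots+s_m=1$. The coefficient of $t_1\cdots t_m\,s^b$ in the integrand is $n!/(b_0!\cdots b_m!)$ times the mixed volume in (\ref{Lbound}). The integral of $s^b$ equals $b_0!\cdots b_m!/n!$. This gives (\ref{Lbound}). The last assertion follows from continuity of mixed volumes.
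\end{proof}

\begin{lemma}\label{volume}
Let $p=(p_1,\ldots,p_m)$, where the frequencies of $p_j$ have length at most $R_j$. Then for any nonnegative integrable functions $w_j$ on $\R$
$$\int_T\prod_jw_j(p_j)\,J_p\,dx\le{\sigma_{n-m}\over\sigma_n}\,\vol(T)\prod_j\Bigl(R_j\int_\R w_j\Bigr).$$
\end{lemma}
\begin{proof}
By the coarea formula, it is enough to show that $Z=Z(p,c)$ has volume at most $\sigma_{n-m}\sigma_n^{-1}\vol(T)\prod R_j$ for every regular value $c$. Let $L$ be a rational subspace of dimension $m$ and $T_L\subset T$ the corresponding subtorus. Apply Lemma \ref{BKK} to the restrictions of $p_j-c_j$ to a translate of $T_L$. It shows that this translate meets $Z$ transversally in at most
$$(2\pi)^{-m}m!\,\kappa_m\vol(T_L)\prod R_j={2\over\sigma_m}\vol(T_L)\prod R_j$$
points. Integrating over $T/T_L$, we get
$$\int_Z\vert\cos(T_xZ,L^\perp)\vert\le{2\over\sigma_m}\vol(T)\prod R_j,$$
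where $\vert\cos\vert$ is the Jacobian of the orthogonal projection $T_xZ\to L^\perp$. By continuity, this holds for all $L$. The mean value of $\vert\cos\vert$ over the Grassmannian is $2\sigma_n/(\sigma_m\sigma_{n-m})$, and the lemma follows.
\end{proof}

\subsection{Systems with almost all roots real}
The density of a periodic discrete subset of $\R^n$ is the number of its points per unit volume.

\begin{proposition}\label{real}
Let $K_1,\ldots,K_n$ have interior points and let $\varepsilon>0$. There exist trigonometric polynomials $u_j$ with a common period lattice and with frequencies in $K_j$, whose nondegenerate common zeros have density at least
$$(1-\varepsilon)(2\pi)^{-n}n!\,\V(K_1,\ldots,K_n).$$
\end{proposition}
\begin{proof}
For a large integer $s$ choose symmetric lattice polytopes $P_j\subset sK_j$, containing the standard basis vectors, such that
$$d:=n!\,\V(P_1,\ldots,P_n)\ge(1-\varepsilon/2)\,s^nn!\,\V(K_1,\ldots,K_n).$$
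The monomials of each $P_j$ embed $({\mathbb C}^*)^n$ in a projective space. By the theorems of Bertini and Bernstein, generic Laurent polynomials $q_1,\ldots,q_{n-1}$ supported in $P_1,\ldots,P_{n-1}$ define an irreducible curve $C$, whose degree in the embedding given by $P_n$ is $d$.

Substitute $z=e^{ix}$. Since $P_j=-P_j$, the real trigonometric polynomials with frequencies in $P_j$ form a real form of the space of Laurent polynomials supported in $P_j$. Hence the generic tuple $(q_1,\ldots,q_{n-1})$ can be chosen real and close to $(\sin x_1,\ldots,\sin x_{n-1})$. Then $C$ contains a real analytic arc $\gamma\subset\R^n/2\pi\Z^n$, along which $dq_1,\ldots,dq_{n-1}$ are linearly independent.

The Hilbert polynomial of $C$ has leading term $td$. Therefore the Laurent polynomials supported in $tP_n$ restrict to a space of functions on $C$ of dimension $r\ge td-O(1)$ as $t\to\infty$. The arc $\gamma$ is Zariski dense in $C$. So the real trigonometric polynomials with frequencies in $tP_n$ restrict to an $r$-dimensional space of real analytic functions on $\gamma$. The Wronskian of this space is nonzero at some point. On a short subarc around this point, no nonzero element has $r$ zeros, counted with multiplicities. Prescribing $r-1$ distinct zeros on the subarc, we obtain a polynomial $p_n$ for which all of them are simple. They are nondegenerate zeros of the system $(q_1,\ldots,q_{n-1},p_n)$.

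Now put
$$p_j=\prod_{i=1}^t(q_j-i\eta),\qquad j=1,\ldots,n-1,$$
where $\eta>0$ is small. For each of the $t^{n-1}$ choices of one factor in every $p_j$, the $r-1$ zeros persist. Different choices give different points, and these points are nondegenerate zeros of $(p_1,\ldots,p_n)$. Their number is at least $t^nd-O(t^{n-1})$. The frequencies of $p_j$ lie in $tP_j\subset tsK_j$. Thus $u_j(x)=p_j(x/ts)$ have the required properties if $t$ is large.
\end{proof}

To obtain large Betti numbers, we pull back real algebraic varieties by a map with many real preimages of a point. Pull-backs are used in a similar way by M.Ancona \cite{An}. We need the following result, due to I.Itenberg and O.Viro \cite{IV} for $m=1$ and contained in B.Bertrand's paper \cite{Ber} for complete intersections. Given $r_1,\ldots,r_m>0$, there is a sequence of nonsingular real complete intersections $Y\subset{\mathbb P}^n$ of degrees $D_j\sim r_jD$, $D\to\infty$, such that $b(Y(\R))\sim b(Y({\mathbb C}))$. By the classical formula for the Euler characteristic of a complete intersection,
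$$b(Y({\mathbb C}))\sim D^nS(r),\qquad S(r)=\sum_{a_1+\ldots+a_m=n,\ a_j\ge1}r_1^{a_1}\cdots r_m^{a_m}.$$

A {\it piece} of the zero set of a map $w:\R^n\to\R^m$ is its intersection $A$ with a smoothly embedded closed ball $\Omega$, provided $0$ is a regular value of both $w\vert_\Omega$ and $w\vert_{\partial\Omega}$. The weight of the piece is $b(A)-b(\partial A)$. The pair $(A,\partial A)$ is preserved, up to diffeomorphism, under $C^1$-small perturbations of $w$. If a closed manifold $Z$ contains disjoint compact submanifolds $A_i$ of codimension $0$, then the Mayer-Vietoris sequence gives
\begin{equation}\label{MV}
b(Z)\ge\sum_i\bigl(b(A_i)-b(\partial A_i)\bigr).
\end{equation}

\begin{proposition}\label{realBetti}
Let $K$ have interior points and let $r_1,\ldots,r_m,\varepsilon>0$. There exist trigonometric polynomials $w_j$ with a common period lattice and with frequencies in $r_jK$, whose zero set contains a periodic family of pieces in disjoint balls, of total weight at least
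$$(1-\varepsilon)(2\pi)^{-n}\beta(r_1K,\ldots,r_mK)$$
per unit volume.
\end{proposition}
\begin{proof}
Decreasing the $r_j$ slightly in the quoted result, we may assume that $D_j\le r_jD$ and $b(Y(\R))\ge(1-\varepsilon/4)D^nS(r)$. Take a generic real hyperplane $\Pi$ as the hyperplane at infinity, and let $G_1=\ldots=G_m=0$ be the affine equations of $Y$. For large $\rho$ the set $A=Y(\R)\cap\{\vert y\vert\le\rho\}$ is a piece. Its complement in $Y(\R)$ is a tubular neighborhood of $(Y\cap\Pi)(\R)$, and $\partial A$ is a double cover of that manifold. Smith's inequality gives $b((Y\cap\Pi)(\R))=O(D^{n-1})$, whence $b(\partial A)=O(D^{n-1})$. By the Mayer-Vietoris sequence, the weight of $A$ is $b(Y(\R))-O(D^{n-1})$ or more. Fix $D$ so large that it is at least $(1-\varepsilon/2)D^nS(r)$.

Let $u=(u_1,\ldots,u_n)$ be given by Proposition \ref{real} for the bodies $K,\ldots,K$ and the number $\varepsilon/2$. Put $w_j(x)=G_j(\tau^{-1}u(x/D))$. The frequencies of $w_j$ lie in $(D_j/D)K\subset r_jK$. For small $\tau>0$, each nondegenerate zero of $u(x/D)$ has a neighborhood that is mapped by $\tau^{-1}u(x/D)$ diffeomorphically onto the ball $\vert y\vert\le\rho$, and these neighborhoods are disjoint. So we get copies of $A$ with density at least $(1-\varepsilon/2)(2\pi D)^{-n}n!\,\vol(K)$. It remains to note that $\beta(r_1K,\ldots,r_mK)=n!\,\vol(K)S(r)$.
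\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{Reduction to the torus}\label{reduction}
By a cube we mean a closed coordinate cube in a chart, and $\vert Q\vert$ is its coordinate volume. Let $\B$ be the $F$-set of unit balls of $g$ in $T^*X$.

\begin{lemma}\label{cubes}
Let $\E_1,\ldots,\E_m$ be $F$-sets, ${\mathfrak B}={\mathfrak B}(\E_1,\ldots,\E_m)$ and $\varepsilon>0$.

{\rm (i)} There are finitely many pairs of cubes $Q_\alpha\subset{\rm int}\,Q'_\alpha$ with $X=\bigcup Q_\alpha$, and convex bodies $K_{j\alpha}$ whose interiors contain $\E_j(x)$ for all $x\in Q'_\alpha$, such that
$$(2\pi)^{-n}\sum_\alpha\vert Q'_\alpha\vert\,\beta(K_{1\alpha},\ldots,K_{m\alpha})\le{\mathfrak B}+\varepsilon.$$

{\rm (ii)} If all $\E_j(x)$ have interior points, then there are finitely many disjoint cubes $Q_\alpha$, and convex bodies $K_{j\alpha}$ contained in $\E_j(x)$ for all $x\in Q_\alpha$, such that
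$$(2\pi)^{-n}\sum_\alpha\vert Q_\alpha\vert\,\beta(K_{1\alpha},\ldots,K_{m\alpha})\ge{\mathfrak B}-\varepsilon.$$

In both cases the cubes can be taken arbitrarily small, with total Riemannian volume within $\varepsilon$ of $\vol(X)$. If $\E_j=r_j\B$, one can take $K_{j\alpha}=\theta r_j\B(x_\alpha)$, where $x_\alpha$ is the center of $Q_\alpha$ and $\vert\theta-1\vert\le\varepsilon$.
\end{lemma}
\begin{proof}
Triangulate $X$ so that each simplex lies in a chart, and consider a fine coordinate grid in that chart. In (i) take the grid cubes meeting the simplex, dilate them slightly, and let $K_{j\alpha}$ be a small neighborhood of $\E_j(x_\alpha)$. In (ii) take the grid cubes inside the simplex, shrink them slightly, and let $K_{j\alpha}=\theta\E_j(x_\alpha)$ with $\theta<1$ close to $1$. By continuity of mixed volumes, both sums approximate the integral defining ${\mathfrak B}$.
\end{proof}

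We regard a cube $Q'$ as a torus by identifying its opposite faces.

\begin{lemma}\label{approx}
Let $\F$ be localized in $\E$. Let $Q\subset{\rm int}\,Q'$ be cubes, and let the interior of $K$ contain $\E(x)$ for all $x\in Q'$. For each $f\in\F(h)$ there is a trigonometric polynomial $p$ on $Q'$ with frequencies in $h^{-1}K$, such that $f-p=O(h^\infty)$ in every $C^s$ norm on a fixed neighborhood of $Q$. Moreover, $\Vert f\Vert_{C^s(X)}=O(h^{-n-s})$.
\end{lemma}
\begin{proof}
Take $\chi$ supported in the interior of $Q'$ and equal to $1$ near $Q$. Expand $\chi f$ in a Fourier series on $Q'$, and let $p$ be the sum of the terms with frequencies in $h^{-1}K$. This sum is real because $K$ is symmetric. By (\ref{decay}), the $C^s$ norm of the remainder is at most
$$C\sum_\omega(1+\vert\omega\vert)^sh^M(1+h\vert\omega\vert)^{-M}=O(h^{M-n-s})$$
for every $M>n+s$. The polynomial $p$ has $O(h^{-n})$ terms with bounded coefficients and with frequencies $O(h^{-1})$. This gives the bound for $f$ on $Q$, and hence on $X$.
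\end{proof}

\begin{lemma}\label{stable}
For each $d$ there is $a>0$ with the following property. Let $L\ge2$, and let $G$ be a map from the ball of radius $L^{-1}$ around $z\in\R^d$ to $\R^d$, such that
$$G(z)=0,\qquad\Vert G\Vert_{C^2}\le L,\qquad\vert\det DG(z)\vert\ge L^{-1}.$$
Then $G$ has no other zeros within distance $2L^{-a}$ of $z$. Any map $\tilde G$ with $\Vert\tilde G-G\Vert_{C^1}\le L^{-2a}$ has a nondegenerate zero within distance $L^{-a}$ of $z$.
\end{lemma}
\begin{proof}
The inverse $S$ of $DG(z)$ has norm $O(L^d)$. For large $a$, both $S\,DG$ and $S\,D\tilde G$ differ from the identity by at most $1/2$ on the ball of radius $2L^{-a}$. So $G$ is injective there and $D\tilde G$ is invertible. Furthermore, $\vert S\tilde G(z)\vert\le L^{-a}/2$. Hence $y\mapsto y-S\tilde G(y)$ is a contraction of the closed ball of radius $L^{-a}$.
\end{proof}

The last lemma collects standard facts of semiclassical analysis.

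\begin{lemma}\label{standard}
{\rm (i)} Let $\psi$ have compact support in a chart. Let $u$ be a real linear combination of exponentials $e^{i\langle\omega,x\rangle}$ with fixed frequencies, lying in $\E(x)$ for all $x\in{\rm supp}\,\psi$, and with bounded coefficients. Then, up to a constant factor, the functions $\psi(x)u(x/h)$ form a family localized in $\E$.

{\rm (ii)} The unit balls of $H(r^2h^{-2})$ form a family localized in $r\B$.

{\rm (iii)} If $u$ belongs to a family localized in $r'\B$ and $r'<r$, then the orthogonal projection of $u$ onto $H(r^2h^{-2})$ differs from $u$ by $O(h^\infty)$ in every $C^s$ norm.
\end{lemma}
\begin{proof}
Assertion (i) follows by integration by parts, since the phase in (\ref{decay}) has no stationary points. For $\varphi\in C_c^\infty(\R)$, the operator $\varphi(-h^2\Delta)$ is a semiclassical pseudodifferential operator. It is microlocally zero outside the support of $\varphi(\vert\xi\vert^2)$, and microlocally the identity on any open set where this function equals $1$; see \cite[Ch.~8]{DS} and \cite[Ch.~14]{Zw}. For (ii), take $\varphi=1$ on $[0,r^2]$, with support in an arbitrarily small neighborhood of this interval. Then $f=\varphi(-h^2\Delta)f$ for $f\in H(r^2h^{-2})$. For (iii), take $\varphi=1$ near $[0,r'^2]$ and $\varphi=0$ on $[r^2,\infty)$. Then $\varphi(-h^2\Delta)u$ lies in $H(r^2h^{-2})$ and differs from $u$ by $O(h^\infty)$ in all Sobolev norms. The projection is a contraction in the Sobolev norms defined by $\Delta$.
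\end{proof}

\subsection{Proof of Theorem \ref{first}}\label{proof1}
(a) Fix $\varepsilon$ and take the cubes from Lemma \ref{cubes}(i). On $Q_\alpha$ approximate $f_j$ by trigonometric polynomials $p_j$ with frequencies in $h^{-1}K_{j\alpha}$, using Lemma \ref{approx}. Lemma \ref{stable} applies to every $h^N$-regular zero of $f$ in $Q_\alpha$, with $L=h^{-A}$ and $A$ depending only on $n$ and $N$. Since $f-p=O(h^\infty)$, for small $h$ each such zero gives a nondegenerate zero of $p$, and different zeros give different ones. By Lemma \ref{BKK},
$$N_{h^N}(f)\le\sum_\alpha{\vert Q'_\alpha\vert\over(2\pi h)^n}\,n!\,\V(K_{1\alpha},\ldots,K_{n\alpha})\le\bigl({\mathfrak B}(\E_1,\ldots,\E_n)+\varepsilon\bigr)h^{-n}.$$
As $\varepsilon$ is arbitrary, (a) follows.

(b) Take the cubes from Lemma \ref{cubes}(ii). Let $u_{j\alpha}$ be given by Proposition \ref{real} for the bodies $K_{j\alpha}$. Let $\psi_\alpha$ be supported in $Q_\alpha$ and equal to $1$ on a concentric cube of almost the same volume, which we call the core. Put
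\begin{equation}\label{patch}
f_j=a\sum_\alpha\psi_\alpha(x)\,u_{j\alpha}(x/h),
\end{equation}
where $a>0$ is a small constant. By Lemma \ref{standard}(i), $f_j$ is localized in $\E_j$. Each nondegenerate zero of $(u_{1\alpha}(x/h),\ldots,u_{n\alpha}(x/h))$ inside the core is a zero of $f$. At such a zero $J_f\ge{\rm const}\cdot h^{-n}\ge1$ for small $h$. The number of these zeros is $h^{-n}+o(h^{-n})$ times the volume of the core times their density. Summing over $\alpha$, we get the assertion, because all losses can be made arbitrarily small.\hfill$\square$

\subsection{Proof of Theorem \ref{second}}\label{proof2}
We use Yomdin's quantitative Sard theorem \cite[Ch.~9]{YC} in the following form. Let a map from a fixed ball in $\R^n$ to $\R^m$, $m\le n$, have $C^{2n}$ norm at most $L\ge1$, and let $\tau\le1$. Then its values at the points where the smallest singular value of the differential is at most $\tau$ form a set of measure at most $CL^C\tau^{1/2}$.

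If $J_f(x)<h^N$, the smallest singular value of $df(x)$ is less than $h^{N/m}$. By Lemma \ref{approx}, the $C^{2n}$ norm of $f$ is $O(h^{-3n})$. So we can fix $N$ such that $\Sigma=f(\{J_f<h^N\})$ has measure at most $h^M$ for small $h$. Let $c\notin\Sigma$ and $Z=Z(f,c)$. In the rest of the proof, $A$ denotes various constants independent of $h$, $f$ and $c$.

We first choose a Morse function on $Z$. Embed $X$ in a Euclidean space and consider the height functions $\varphi_v(x)=\langle v,x\rangle$, $\vert v\vert=1$. In a ball of radius $h^A$ around each of its points, $Z$ is a graph of bounded slope. Hence $\vol(Z)\le h^{-A}$. Consider the Gauss map $(x,v)\mapsto v$ on the unit normal bundle of $Z$ in the Euclidean space. The preimages of $v$ are the critical points of $\varphi_v\vert_Z$, and the absolute value of the Jacobian at $(x,v)$ is $\vert\det{\rm Hess}_x(\varphi_v\vert_Z)\vert$. By the area formula, the image of the set where it is less than $\tau$ has measure $O(\tau\vol(Z))$. Therefore we can choose $\varphi=\varphi_v$ so that
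$$\vert\det{\rm Hess}(\varphi\vert_Z)\vert\ge h^A$$
at all critical points. By the Morse inequalities, $b(Z)$ does not exceed the number of these points.

Take the cubes from Lemma \ref{cubes}(i). The critical points in $Q_\alpha$ correspond to the zeros of
$$G(x,\mu)=\Bigl(f(x)-c,\ d\varphi(x)-\sum_j\mu_j\,df_j(x)\Bigr).$$
At such a zero $\vert\mu\vert\le h^{-A}$. The matrix $DG$ is a bordered Hessian, so $\vert\det DG\vert$ equals $J_f^2\,\vert\det{\rm Hess}(\varphi\vert_Z)\vert$ up to a factor bounded above and below. Thus Lemma \ref{stable} applies in dimension $n+m$ with $L=h^{-A}$.

The functions $\varphi_v$ do not depend on $h$. Up to a constant factor, they form a family localized in the zero section. By Lemma \ref{approx}, we can replace $\varphi$ by a trigonometric polynomial $p_0$ with frequencies in $h^{-1}K_0$, where $K_0$ is an arbitrarily small fixed ball. Likewise we replace $f_j-c_j$ by $p_j$ with frequencies in $h^{-1}K_{j\alpha}$. This changes $G$ by $O(h^\infty)$ in the $C^1$ norm near its zeros. Hence different critical points in $Q_\alpha$ give different nondegenerate solutions of (\ref{Lsystem}). By Lemma \ref{Lagrange}, their number is at most
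$$(2\pi h)^{-n}\vert Q'_\alpha\vert\,\bigl(\beta(K_{1\alpha},\ldots,K_{m\alpha})+\varepsilon'\bigr),$$
where $\varepsilon'\to0$ as $K_0$ shrinks. Summing over $\alpha$, we obtain (\ref{bound2}), with $2\varepsilon$ in place of $\varepsilon$.\hfill$\square$

\subsection{Proof of Theorem \ref{third}}\label{proof3}
The vector with coordinates $(k_j/k)^{1/n}$ ranges over a compact subset of $(0,\infty)^m$. So it is enough to prove the theorem when this vector is close to a given $(r_1,\ldots,r_m)$. Define $h$ by
$$k=(2\pi h)^{-n}\kappa_n\vol(X).$$
Fix a small $\eta>0$. By Weyl's law, if $\vert(k_j/k)^{1/n}-r_j\vert<\eta/2$ and $k$ is large, then
$$H\bigl((r_j-\eta)^2h^{-2}\bigr)\subset V(k_j)\subset H\bigl((r_j+\eta)^2h^{-2}\bigr).$$
Furthermore,
$${\mathfrak B}(r_1\B,\ldots,r_m\B)\,h^{-n}=n!\,k\,S(r)={\mathfrak B}(r_1^nk,\ldots,r_m^nk).$$
Part (a) now follows from Lemma \ref{standard}(ii) and Theorems \ref{first}(a) and \ref{second}, applied to $\E_j=(r_j+\eta)\B$.

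To prove (b), apply Lemma \ref{cubes}(ii) to $\E_j=(r_j-2\eta)\B$, with homothetic bodies $K_{j\alpha}$. Form the functions (\ref{patch}), using the polynomials of Proposition \ref{real} if $m=n$ and those of Proposition \ref{realBetti} if $m<n$. Let $f_j$ be their projections onto $H((r_j-\eta)^2h^{-2})\subset V(k_j)$. By Lemma \ref{standard}(iii), the projection changes them by $O(h^\infty)$ in the $C^1$ norm.

Thus, on each core and in the variable $x/h$, the map $f-c$ differs from a fixed periodic map by at most $\vert c\vert+O(h^\infty)$ in the $C^1$ norm. If $\vert c\vert$ is less than a constant independent of $h$, then the nondegenerate zeros, respectively the pieces, of the periodic map persist. For almost all $c$ the set $Z(f,c)$ is a closed manifold, and (\ref{MV}) bounds $b(Z(f,c))$ from below by the total weight of the pieces. As in \ref{proof1}, this weight is at least $(1-\varepsilon){\mathfrak B}$ if $\eta$ and the other losses are small. For $m=n$, the persisting zeros of $f$ still satisfy $J_f\ge{\rm const}\cdot h^{-n}\ge1$.\hfill$\square$

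\subsection{Proof of Theorem \ref{fourth}}\label{proof4}
Put $\Lambda_j=\sqrt{\lambda_j}$ and $\delta_j=\lambda_j^{-N}$, and assume that $\Lambda_1\le\ldots\le\Lambda_m$. Let $w_j$ be the indicator function of $[-\delta_j,\delta_j]$ divided by $2\delta_j$. By the coarea formula,
$${\mathfrak A}(f)=\int_X\prod_jw_j(f_j)\,J_f\,dx.$$

{\it Upper bound.} Apply Lemma \ref{cubes}(i) to $\B$. Give the torus $Q'_\alpha$ the constant metric $g(x_\alpha)$. For small cubes it differs from $g$ by a factor arbitrarily close to $1$, so we may use it in the computation. We apply Lemmas \ref{standard}(ii) and \ref{approx} to each $f_j$ with its own parameter $h=\Lambda_j^{-1}$. This gives trigonometric polynomials $p_j$ with frequencies of length at most $(1+\varepsilon)\Lambda_j$, such that $f_j-p_j=O(\Lambda_j^{-\infty})$ in $C^1(Q_\alpha)$.

For large $\Lambda_1$ we have $w_j(f_j)\le w_j^+(p_j)$ on $Q_\alpha$, where $w_j^+$ is the indicator function of $[-(1+\varepsilon)\delta_j,(1+\varepsilon)\delta_j]$ divided by $2\delta_j$. The difference $df_1\wedge\ldots\wedge df_m-dp_1\wedge\ldots\wedge dp_m$ is the sum over $j$ of the forms
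$$df_1\wedge\ldots\wedge df_{j-1}\wedge(df_j-dp_j)\wedge dp_{j+1}\wedge\ldots\wedge dp_m.$$
For $i\le j$, both $\vert df_i\vert$ and $w_i^+$ are bounded by a fixed power of $\Lambda_j$. Hence the norm of the $j$-th form, multiplied by $\prod_iw_i^+(p_i)$, is at most
$$O(\Lambda_j^{-\infty})\prod_{i>j}w_i^+(p_i)\ \vert dp_{j+1}\wedge\ldots\wedge dp_m\vert.$$
By Lemma \ref{volume}, applied to $p_{j+1},\ldots,p_m$, the integral of this expression is
$$O(\Lambda_j^{-\infty})\,\Lambda_{j+1}\cdots\Lambda_m=o(\Lambda_1\cdots\Lambda_m).$$
Applying the same lemma to $p_1,\ldots,p_m$, we find that the contribution of $Q_\alpha$ to ${\mathfrak A}(f)$ is at most
$$\Bigl((1+\varepsilon)^{2m}\,{\sigma_{n-m}\over\sigma_n}\,\vol(Q'_\alpha)+o(1)\Bigr)\Lambda_1\cdots\Lambda_m.$$
It remains to sum over $\alpha$ and let $\varepsilon\to0$.

{\it Lower bound.} Take small disjoint cubes from Lemma \ref{cubes}(ii). A ball is a zonoid \cite{Sch}. So for each cube we can choose covectors $v_1,\ldots,v_s$ such that the zonotope $P=\sum_l[-v_l,v_l]$ satisfies
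$$(1-3\varepsilon)\B(x)\subset P\subset(1-\varepsilon)\B(x),\qquad x\in Q_\alpha.$$
Let $U(\theta)=a\prod_{l=1}^s\cos\theta_l$, where $a>0$ is a small constant. Let $\theta^1,\ldots,\theta^m$ be independent uniformly distributed points of $(\R/2\pi\Z)^s$. On $Q_\alpha$ consider the function
$$\psi_\alpha(x)\,U(\vartheta^j),\qquad\vartheta^j_l=\theta^j_l+\Lambda_j\langle v_l,x\rangle.$$
Sum these functions over the cubes, and let $f_j$ be the projection of the sum onto $H(\lambda_j)$. The frequencies of $U(\vartheta^j)$ lie in $\Lambda_jP$. By Lemma \ref{standard}, at a point $x$ of the core
$$f_j(x)=U(\vartheta^j)+o(\delta_j),\qquad\Lambda_j^{-1}df_j(x)=\sum_l\partial_lU(\vartheta^j)\,v_l+o(1),$$
and the points $\vartheta^j$ are again independent and uniform.

As $\delta\to0$, the uniform measure on $\{\vert U\vert\le\delta\}$, divided by $2\delta$, converges near the smooth part of $\{U=0\}$. On the hypersurface $\cos\theta_l=0$ the limit is $\vert\partial_lU\vert^{-1}$ times a uniform measure of total mass $1/\pi$. On this hypersurface the above sum reduces to $\partial_lU\cdot v_l$. Restricting to compact subsets of the smooth part and then exhausting it, we obtain
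$$\liminf\ {{\bf E}\bigl[\prod_jw_j(f_j(x))\,J_f(x)\bigr]\over\Lambda_1\cdots\Lambda_m}\ \ge\ {1\over\pi^m}\sum_{l_1,\ldots,l_m}\vert v_{l_1}\wedge\ldots\wedge v_{l_m}\vert,$$
where ${\bf E}$ is the expectation. The right hand side is $m!\,(2\pi)^{-m}$ times the $m$-th intrinsic volume of $P$. For the unit ball the intrinsic volume is $\binom nm\kappa_n/\kappa_{n-m}$, and the product equals $\sigma_{n-m}/\sigma_n$. So the right hand side is at least $(1-3\varepsilon)^m\sigma_{n-m}/\sigma_n$. Integrating over the cores and using Fatou's lemma, we get the required lower bound for ${\bf E}\,{\mathfrak A}(f)$, and hence for the supremum.\hfill$\square$

\subsection{Proof of Proposition \ref{conj}}\label{proof5}
Take an embedded circle $\gamma\subset(0,1)^n$ that does not lie in a hyperplane. Its normal bundle is trivial. Therefore, after a small perturbation of $\gamma$, there is a $\Z^n$-periodic trigonometric map $u=(u_2,\ldots,u_n)$ with the following property: in a closed tubular neighborhood $\Omega\subset(0,1)^n$ of $\gamma$, the zero set of $u$ is regular and coincides with $\gamma$. The convex hull of $\gamma$ contains a ball with center $o$ and radius $\rho>0$.

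Fix finitely many cutoff functions $\psi$, supported in charts, such that the interiors of the sets $\{\psi=1\}$ cover $X$. Choose one of them. For $y\in[0,1]^n$ and $j\ge2$, let $f_j$ be the normalized projection of $\psi(x)u_j(x/h-y)$ onto $H(R^2h^{-2})$, where $R$ is a large constant. The normalizing factors are bounded above and below for small $h$. By Lemma \ref{standard}, each set $\Omega_z=h(\Omega+y+z)$, $z\in\Z^n$, lying in $\{\psi=1\}$, contains a closed curve of common zeros of $f_2,\ldots,f_n$ at distance $o(h)$ from $h(\gamma+y+z)$. Also, $\vert(f_2,\ldots,f_n)\vert\ge\delta$ on $\partial\Omega_z$ for a fixed $\delta>0$.

Let $f_1$ be a normalized eigenfunction with eigenvalue $\lambda>0$. Let $S$ be a compact subset of the regular part of its nodal set, lying in the interior of $\{\psi=1\}$. If the point $h(o+y+z)$ is within $\rho h/2$ of $S$ and $h$ is small, then $f_1$ changes sign on the curve in $\Omega_z$. So $\Omega_z$ contains a zero of $f$. Zeros in different sets $\Omega_z$ lie in different components of $\{\vert f\vert<\delta\}$.

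The mean number of such $z$, taken over $y$, is $h^{-n}$ times the volume of the $\rho h/2$-neighborhood of $S$. For small $h$ it is at least $C^{-1}h^{1-n}\vol_{n-1}(S)$, where $C$ does not depend on $f_1$. Comparing with (\ref{conjectured}), we get $\vol_{n-1}(S)\le C'\sqrt\lambda$. The singular part of the nodal set has dimension at most $n-2$, see \cite{HS}, and the proposition follows.\hfill$\square$

\end{document}
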